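# Approximating the Art Gallery Problem with Vertex Guards in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vertex guard problem asks for the fewest vertices of a simple $n$-gon that together see the whole polygon. We give a Las Vegas algorithm that finds an $O(\alpha(\mathrm{OPT}))$-approximation in $O(n^{8/5+\delta})$ time, where $\alpha$ is the inverse Ackermann function and $\delta>0$ is any constant. The time drops to near linear when $\mathrm{OPT}\le n^{1/4-\delta}$. The best earlier worst-case bound for any polylogarithmic ratio was $O(n^3)$, due to King and to Jang and Kwon (2011), and discretizing the polygon in the usual way already takes quadratic time. The same tools approximate minimum dominating set in the visibility graph of a given simple polygon, within the same ratio, in deterministic near-linear time.

## 1 Introduction

The art gallery problem is among the oldest covering problems in computational geometry. Many other geometric covering problems can now be approximated in near-linear time [4]. Guarding has remained much slower, because the set to be covered is a continuum and a single guard may cover a region of linear complexity. This paper concerns how fast a good guard set can be found.

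**The vertex guard problem.** Let $P$ be a closed simple polygon with a set $V$ of $n$ vertices. Two points *see* each other if the segment between them lies in $P$. We seek a smallest subset of $V$ that sees every point of $P$, and write $\mathrm{OPT}$ for its size. The problem is NP-hard [24] and APX-hard [16].

Ghosh [17] gave an $O(\log n)$-approximation in 1987, and King and Kirkpatrick [23] lowered the ratio to $O(\log\log\mathrm{OPT})$. A constant ratio is claimed in a preprint of Bhattacharya, Ghosh, and Pal [8]. Ashur, Filtser, and Katz [7] report an error in its treatment of interior points, and prove a constant ratio for weakly visible polygons.

**Running times.** Ghosh's algorithm took $O(n^5)$ time, which he later reduced to $O(n^4)$. Efrat and Har-Peled [15] obtained an $O(\log\mathrm{OPT})$-approximation in $\tilde O(n\cdot\mathrm{OPT}^2)$ expected time. (The notation $\tilde O$ hides factors polylogarithmic in $n$.) In 2011, King [22] and Jang and Kwon [21] reached $O(n^3)$, in King's case with ratio $O(\log\log \mathrm{OPT})$. We know of no improvement since.

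The cubic algorithms solve a set cover instance on the cells of minimal visibility. There can be $\Theta(n^2)$ such cells [9, 22], so a subquadratic algorithm must guarantee that all of them are covered while looking at almost none.

**New results.** We compute an $O(\alpha(\mathrm{OPT}))$-approximation in time
$$\tilde O\big(n+(n\cdot\mathrm{OPT})^{4/5+\delta}\big)$$
(Theorem 10). This is truly subquadratic for every input. Along the way we show that any $k$ vertices that guard the boundary can be extended, in near-linear time, to $O(k)$ vertices that guard the polygon (Lemma 4). Results of this kind were known for unrestricted point guards [1] and for vertex guards in weakly visible polygons [7].

**Remarks.** Like King [22], we use the real RAM and assume that no three vertices are collinear. The output always guards all of $P$ and always meets the size bound. Only the running time is random, and its bound holds with high probability (w.h.p.), meaning $1-n^{-c}$ for any chosen constant $c$. Our ratio is not constant, and we do not claim that the exponent $8/5$ is optimal.

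**Techniques.** We label a hidden guard L or R according to the first turn of the shortest path to it. After a few guards are added at branching points of shortest paths, the labels at any unguarded point have a rigid pattern (Section 3). This has two consequences.

First, it gives quickly computable $\varepsilon$-nets. Here we follow King and Kirkpatrick [23] in cutting the boundary into fragments of small weight, and we select triples of fragment ends in the manner of the interval chains of Alon et al. [5].

Second, it leaves only one kind of unguarded point to search for: a boundary point that looks through the gap between two consecutive guards. We find these points by halfspace range reporting in $\mathbb R^8$, which is the source of the exponent (Section 4.2). The underlying representation of visibility is a variant of the compact representations of Agarwal et al. [2] and Cardinal and Yuditsky [11].

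The outer algorithm combines known methods. We use multiplicative weights [10] as organized by Agarwal and Pan [4], and Clarkson's scheme [14] of solving a random sample and then its violators. Reaching poorly covered elements by range searching, without scanning the instance, is a technique used by Chan and He [12] for dynamic set cover.

**Application to visibility graphs.** If only finitely many given boundary points have to be guarded, the search is unnecessary and the algorithm takes deterministic near-linear time. This includes dominating set in the visibility graph (Section 5).

## 2 Review of Shortest Paths and Visibility

We orient $\partial P$ counterclockwise. Let $N(x)$ be the set of vertices that see $x$. A point is *generic* if it lies on no line through two vertices, except that a boundary point may lie on the line of its own edge. Visibility regions are closed, so a set of vertices that sees all generic interior points guards $P$. If $x$ is a generic boundary point, all sufficiently close interior points have the same set $N(x)$.

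For $z\in\partial P$, let $z^+$ and $z^-$ be generic boundary points infinitesimally after and before $z$. They are handled symbolically.

**Shortest paths.** Write $\pi(x,y)$ for the shortest path in $P$. We use three standard facts [19].

* Every locally shortest path is the unique shortest path between its ends. A shortest path meets another shortest path, and in particular a segment in $P$, in a connected set.
* For a segment $pq\subset P$, the paths $\pi(z,p)$ and $\pi(z,q)$ coincide up to a point $a$. If $a\notin pq$, they continue as convex chains that bend away from each other and bound a *funnel* inside the triangle $apq$. A ray from $a$ strictly between their first edges reaches the relative interior of $pq$ without touching $\partial P$ on the way. A shortest path from $z$ to a point of $pq$ follows one of the two paths and ends with one straight segment.
* The part of an edge seen by a point is an interval.

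After $\tilde O(n)$ preprocessing, we can obtain a representation of $\pi(x,y)$ that supports binary search [18], and shoot a ray [20], in $\tilde O(1)$ time.

For vertices $p,q$ and a boundary point $r$, define $\operatorname{apex}(p;q,r)$ as the last vertex of $P$ on the common part of $\pi(p,q)$ and $\pi(p,r)$. Binary search along $\pi(p,q)$ finds it in $\tilde O(1)$ time.

**Directions and types.** Fix a generic point $x$. The *direction* $\theta(y)$ of a boundary point $y$ is that of the first edge of $\pi(x,y)$. The *type* of $y$ is $0$ if $x$ sees $y$. Otherwise it is $L$ or $R$, according to whether this path first turns left or right.

As $y$ traverses $\partial P$, the direction $\theta(y)$ rotates weakly counterclockwise. It makes one full turn if $x$ is interior, and a half turn if $x$ is on the boundary and the traversal starts at $x$. In words over types, $R^*$ means zero or more $R$'s and $R^+$ means one or more.

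**Pockets.** Let $x$ be generic and interior. The components of the part of $P$ hidden from $x$ are its *pockets*. Each is cut off by a *window* $vv'$, a chord that extends the segment from $x$ to a vertex $v$, called the *anchor*. Both edges at $v$ lie on one side of the line $xv$, and the pocket adjoins the window on that side.

The points of a left pocket have type $L$, and the pocket contains the open boundary arc from $v'$ to $v$. The points of a right pocket have type $R$, and the pocket contains the open arc from $v$ to $v'$. In both cases, the closure of this arc is exactly the set of boundary points with direction $\theta(v)$. A shortest path with both ends outside a pocket does not enter it.

## 3 Placing Guards at Apexes

All statements in this section have mirror images, obtained by reversing the orientation and exchanging $L$ with $R$.

### 3.1 The View from an Unguarded Point

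**Lemma 1.** *Let $x$ be a generic interior point, and let $p$ be a vertex of type $L$ with anchor $v$. Suppose that each of $q,r$ either equals $v$ or has direction in $(\theta(p),\theta(p)+\pi)$, and that no pocket contains both. Then $x$ sees $\operatorname{apex}(p;q,r)$.*

*Proof.* Let $vv'$ be the window of $p$. Extend the segment $vx$ beyond $x$ to a boundary point $v''$. If $q\ne v$, then $q$ lies on the open arc from $v$ to $v''$. Thus $\pi(p,q)$ must meet both chords $vv'$ and $vv''$. Their union is a segment, so $\pi(p,q)$ contains $v$. This also holds if $q=v$, and likewise for $r$.

The apex therefore lies on both $\pi(v,q)$ and $\pi(v,r)$. Since $v$ is in no pocket, a pocket containing the apex would contain both $q$ and $r$. ∎

Let $M\subseteq V$ be a set of $k\ge3$ *marks*. Regard the marks, in boundary order, as the corners of an abstract convex polygon, and fix any triangulation $T$ of it. Let $B(M)$ consist of $M$ and the three apexes of each triangle of $T$, one for each choice of the first argument. Then $|B(M)|\le4k$.

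Write $[p,r]$ for the sequence of marks from $p$ counterclockwise to $r$. Call it *narrow* if $\theta$ advances along it by an angle in $(0,\pi)$.

**Lemma 2.** *If a generic interior point $x$ sees no vertex of $B(M)$, then one of the following holds.*

*(a) The marks have at most two directions.*

*(b) Some narrow $[p,r]$ contains all marks, and its types read $R^+L^+$.*

*(c) $T$ has a counterclockwise triangle $(s,p,r)$ such that $[s,p]$, $[p,r]$, $[r,s]$ are narrow and every mark outside $[p,r]$ has the direction of $s$, $p$, or $r$. Moreover, either $[p,r]$ reads $R^+L^+$, or all marks have the same type.*

*Proof.* All marks are hidden. Marks with the same direction share a pocket and hence a type. No two marks have opposite directions, since $x$ is generic.

We first show by induction on its length that a narrow $[p,r]$ reads $R^+L^+$ whenever $pr$ is an edge of $T$ and $[p,r]$ has at least three directions. Take the triangle $(p,q,r)$ of $T$ with $q\in[p,r]$. If $q$ has the direction of $p$ or of $r$, apply induction to $[q,r]$ or $[p,q]$, respectively.

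Otherwise, Lemma 1 and its mirror image force $p$ to have type $R$ and $r$ to have type $L$. By symmetry assume that $q$ has type $R$. Then $[p,q]$ has only two directions, since with three it would end in $L$ by induction. So $[p,q]$ reads $R^+$. The sequence $[q,r]$ reads $R^+L^+$, either by induction or because it has only two directions. This completes the induction.

Now suppose that (a) fails. If $\theta$ advances by more than $\pi$ between two consecutive marks $r,p$, the statement just proved gives (b).

Otherwise the directions, viewed as points on the unit circle, contain the origin in the interior of their convex hull. Separate coinciding points slightly, preserving the cyclic order. Then $T$ becomes a geometric triangulation. The triangle containing the origin divides the marks into three narrow sequences.

At most one of these has three or more directions, since the common end of two such sequences would have both types. If one does, call it $[p,r]$. If none does, there are exactly three directions. Then either all types agree, or some corner $p$ of type $R$ is followed by a corner $r$ of type $L$. In each case (c) holds. ∎

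### 3.2 Constructing Nets

Suppose that the vertices have positive weights $\omega$ with total $W$, and let $t\ge1$. We want a small set that sees every generic point $x$ with $\omega(N(x))\ge W/t$. By Section 2, it suffices to consider interior points.

We use the partial-products scheme of Alon and Schieber [6] in the following form. For a sequence of $k$ elements, one can construct $O(k)$ *canonical intervals* in $O(k)$ time. They include all singletons, and each of the others is the concatenation of two canonical intervals, its *children*. Every interval of the sequence is a concatenation of at most $h=O(\alpha(k))$ canonical intervals.

**The construction.** Let $\rho=\lceil c_0t\alpha(t)\rceil$ for a large constant $c_0$. In one scan, choose marks $m_0,\dots,m_{k-1}$, with $3\le k\le\rho+3$, so that the vertices in each *gap* strictly between consecutive marks weigh at most $W/\rho$.

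Build canonical intervals on the $k-1$ gaps from $m_0$ to $m_{k-1}$. Start with the set $B(M)$. For each canonical interval whose children run from $m_i$ to $m_j$ and from $m_j$ to $m_l$, add $\operatorname{apex}(m_i;m_j,m_l)$ and $\operatorname{apex}(m_l;m_i,m_j)$. The resulting set has size $O(\rho)$.

**Analysis.** Suppose that $x$ sees none of these vertices. Call a gap a *jump* if its two marks have different directions.

By Lemma 2, the marks split cyclically into at most three runs, each having a single type and spanning an angle less than $\pi$. Cutting before $m_0$ gives at most four runs.

No canonical interval inside a run contains two jumps. If one did, we could descend to an interval whose children contain one jump each. Its three marks would have the same type and three distinct directions within an angle less than $\pi$. By Lemma 1 or its mirror image, $x$ would see one of the two apexes added for it. Thus each run contains at most $h$ jumps, and there are at most $4h+4$ jumps in all.

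If all marks share a pocket, then $N(x)$ lies in one gap. Otherwise every gap that is not a jump lies inside a pocket. In either case $\omega(N(x))\le(4h+4)W/\rho<W/t$, provided $c_0$ is large enough. This proves the next lemma.

**Lemma 3.** *Given positive vertex weights of total $W$ and a number $t\ge1$, we can find in $\tilde O(n)$ time a set of $O(t\alpha(t))$ vertices that sees every generic point $x$ with $\omega(N(x))\ge W/t$.*

### 3.3 Reducing the Interior to the Boundary

A generic boundary point $x$ is *blind* for $M$ if the types of the marks, read counterclockwise from $x$, form a word $R^*L^*$. In particular, a blind point sees no mark. We show that blind points are the only obstacle to extending $M$ cheaply to a guard set.

**The construction.** Start with $M^*=B(M)$. Consider each triangle of $T$ in each of its three counterclockwise labelings $(s,p,r)$, and let $a=\operatorname{apex}(s;p,r)$.

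If $a\notin\{p,r\}$, shoot a ray from $a$ through the midpoint of the next vertices of $\pi(a,p)$ and $\pi(a,r)$. If the ray starts into the interior of $P$, let $y$ be the first boundary point it hits. Let $m$ and $m'$ be the first mark after $y$ and the last mark before $y$. Add $\operatorname{apex}(m;p,y)$ and $\operatorname{apex}(m';r,y)$ to $M^*$.

This construction is mirror symmetric, and $|M^*|\le10k$. Suppose now that a generic interior point $x$ sees no vertex of $M^*$. We will produce a blind point.

**Finding a separating direction.** We claim that there is a direction $\phi$ such that
$$\text{all marks of type }R\text{ have directions in }(\phi-\pi,\phi),\text{ and all of type }L\text{ in }(\phi,\phi+\pi).\tag{1}$$

In case (a) of Lemma 2, each direction restricts $\phi$ to an open half circle. Two such half circles are not complementary, by genericity, so they intersect. In case (b), take $\phi$ between the last $R$ and the first $L$.

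In case (c), assume by symmetry that $s$ has type $R$. Then $[p,r]$ reads $R^+L^*$. Measure angles so that $\theta(s)=0$. Then
$$0<\theta(p)<\pi<\theta(r)<\theta(p)+\pi .$$
Let $q$ be the last mark of type $R$ in $[p,r]$. If $\theta(q)<\pi$, any $\phi$ slightly larger than $\theta(q)$ satisfies (1). It remains to rule out $\theta(q)>\pi$.

The vertex $a=\operatorname{apex}(s;p,r)$ is hidden. Its pocket contains an end of $\pi(s,p)$ and an end of $\pi(s,r)$, so it is the pocket of $s$. The paths $\pi(a,p)$ and $\pi(a,r)$ share only $a$, so they reach the window of this pocket at different points and form a funnel. The ray of the construction is therefore defined, and it leaves the pocket through the window.

Since this is a right pocket, the ray crosses the line of sight from right to left. From then on, its polar angle about $x$ increases and stays in $(0,\pi)$. It can thus enter only a left pocket, and it cannot leave that pocket again. Consequently,
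$$0<\theta(y)<\pi,\qquad\text{and }y\text{ does not have type }R.$$

The two paths leave $a$ on opposite sides of the chord $ay$ and do not meet it again. The chord therefore separates $p$ from $r$. As $a,p,r$ occur in counterclockwise order, $y$ lies on the open boundary arc from $p$ to $r$.

If $\theta(q)>\pi$, then $y$ precedes $q$ on this arc. Hence $m\in[p,q]$, and $m$ has type $R$. The point $y$ lies between $p$ and $m$ and belongs to neither of their pockets, so these pockets differ. We obtain
$$\theta(m)-\pi<\theta(p)\le\theta(y)\le\theta(m),\qquad\theta(p)<\theta(m).$$
If $\theta(y)=\theta(m)$, then $y$ is the anchor of $m$, because it precedes $m$ and is outside its pocket. The mirror image of Lemma 1 now says that $x$ sees $\operatorname{apex}(m;p,y)\in M^*$. This contradiction proves (1).

**Moving to the boundary.** Condition (1) is open. We may therefore assume that the ray from $x$ in direction $\phi-\pi$ first hits $\partial P$ at a generic point $x'$. We claim that every mark has the same type at $x'$ as at $x$.

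Let $g$ be a mark of type $R$ at $x$, with anchor $v$. By (1), $x'$ is strictly to the right of the directed line $xv$. Since $x$ sees both $x'$ and $v$, the path $\pi(x',v)$ is a convex chain in the triangle $xx'v$, and all of its turns are right turns.

This path arrives at $v$ from the right of the line $xv$, outside the pocket. The path $\pi(v,g)$ leaves $v$ to the right of the same line, inside the pocket. The exterior angle of $P$ at $v$ lies between these two edges. So the concatenation turns right around $v$ and is locally shortest. It is therefore $\pi(x',g)$, and its first turn is a right turn. Type $L$ is symmetric.

Starting at $x'$, the boundary passes through the directions $(\phi-\pi,\phi)$ and then $(\phi,\phi+\pi)$. By (1), $x'$ is blind. We summarize as follows.

**Lemma 4.** *Given a set $M$ of $k\ge3$ vertices, we can compute in $\tilde O(n)$ time a set $M^*\supseteq M$ of at most $10k$ vertices with the following property. If no point is blind for $M$, and in particular if $M$ guards $\partial P$, then $M^*$ guards $P$.*

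## 4 Guarding the Polygon

We run the algorithm with $t=1,2,4,\dots$ until a run succeeds. A successful run returns $O(t\alpha(t))$ guards, and a run can fail only if $t<\mathrm{OPT}$. We first guard finite sets of boundary points, then show how to locate what a guard set misses, and finally combine the two.

### 4.1 Algorithm for a Finite Set of Points

#### 4.1.1 Data structures

**Blocks.** Triangulate $P$ and split it recursively along balanced diagonals [13]. The recursion has depth $O(\log n)$, and the subpolygons at each level have total size $O(n)$.

Suppose that a diagonal $d=pq$ splits a subpolygon into $P'$ and $P''$; we consider both orders of the two parts. Let $E$ be the set of edges of $P$ in $P'$. The vertices of $P''$ other than $p,q$ form $O(\log n)$ maximal runs of consecutive vertices of $P$. For each run $A$, we create a *block* $(d,E,A)$.

The diagonal also splits all of $P$ into a *near side*, containing $E$, and a *far side*, containing $A$. Draw $d$ horizontally, with $p$ on the right and the near side locally below it.

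An edge $e$ belongs to $O(\log^2n)$ blocks. Their sets $A$ partition $V$, apart from the three corners of the triangle containing $e$, which see all of $e$. A vertex that is not at an end of its run has both of its edges in $P''$, so it plays this role in only $O(\log n)$ blocks.

**Pieces and active vertices.** For $v\in A$, let $J(v)$ be the smallest open arc of the near boundary that contains all generic points of the near boundary seen by $v$. It is empty if $\pi(v,p)$ and $\pi(v,q)$ have the same first edge. Otherwise, we find its ends by shooting two rays from $v$ infinitesimally inside the cone between these first edges.

For every block, cut the edges of $E$ at the ends of the arcs $J(v)$. Cut them also at the breakpoints of the shortest path maps of $p$ and $q$ in $P'$, which have linear size and take linear time to compute [19]. Altogether, this divides $\partial P$ into $O(n\log n)$ open segments, called *pieces*.

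Fix a piece $\sigma$ and one of its blocks. The first vertex $a$ of $\pi(x,p)$ and the first vertex $b$ of $\pi(x,q)$ do not depend on $x\in\sigma$. If $a=b$, no generic point of $\sigma$ sees a vertex of $A$. Call $v\in A$ *active* if $a\ne b$ and $\sigma\subseteq J(v)$. Every vertex of $A$ that sees a generic point of $\sigma$ is active.

**Lemma 5.** *For generic $x\in\sigma$, an active vertex $v$ has type $R$ if it is right of the directed line $xa$, type $L$ if it is left of the directed line $xb$, and type $0$ otherwise. Furthermore:*

*(i) Along $A$, the active vertices read $R^*0^*L^*$.*

*(ii) As $x$ moves forward along $\sigma$, in direction $u$, the type of $v$ can change only from $L$ to $0$ or from $0$ to $R$. The first change happens on the line $bv$ and implies $\det(u,v-b)>0$. The second happens on the line $av$ and implies $\det(u,v-a)>0$.*

*Proof.* Since $x\in J(v)$, the vertex $v$ sees generic points $y_1,y_2$ of the near boundary on either side of $x$. The chords $vy_1$ and $vy_2$, together with the arc through $x$, bound a simple polygon containing $\pi(x,v)$. All bends of the path are therefore on this arc. The path crosses the relative interior of $d$ at a point $o$ and continues straight to $v$. In particular, $v$ is above the line of $d$.

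Since $a\ne b$, the funnel from $x$ to $d$ lies in the triangle $xpq$, below that line. There are three possibilities. The path $\pi(x,o)$ is a segment between the rays $xa$ and $xb$, or starts with $xa$ and turns only right, or starts with $xb$ and turns only left. All its edges point upward. So $v$ lies between the two lines, right of $xa$, or left of $xb$, respectively. These three regions are disjoint above the line of $d$, which proves the first assertion. Statement (i) follows because $\theta$ is monotone along $A$.

For (ii), suppose that $v$ changes sides of the line $xa$. Then $a$ is not on the line of $\sigma$, so it is strictly to the left of $\sigma$. At the moment of change, $v$ lies on the ray $xa$ beyond $a$, since $v$ is above the line of $d$. Hence $\det(u,v-a)>0$. The quantity $\det(a-x,v-a)$ therefore decreases as $x$ advances, and $v$ passes from left to right. The same argument applies to $b$. ∎

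For each block, we store every $v\in A$ in a three-dimensional range tree, keyed by its rank in $A$ and the two ends of $J(v)$. Given a generic boundary point $x$, Lemma 5(i) lets us find the rank interval of the visible active vertices by binary search. Thus $N(x)$ is a disjoint union of three vertices and $O(\log^2n)$ orthogonal ranges.

It follows that, after $\tilde O(n)$ preprocessing, we can change a vertex weight or compute $\omega(N(x))$ in $\tilde O(1)$ time, and list $N(x)$ in $\tilde O(|N(x)|)$ time.

#### 4.1.2 Computing a solution

Let $X$ be a finite set of generic boundary points. We apply the method of Agarwal and Pan [4].

First, Lemma 3 with unit weights guards all points with $|N(x)|\ge n/t$. We remove these from $X$.

We then start from unit weights and work in rounds. Let $W_0$ be the total weight at the start of a round. We scan $X$, and for each point $x$ we repeatedly double all weights in $N(x)$ while $\omega(N(x))<W_0/(2t)$. After $2t$ doubling steps, the round is *full* and a new round starts. After more than $\log_2n$ full rounds, we declare failure.

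A round at most doubles the total weight. So if a scan finishes, every point of $X$ sees at least a $1/(4t)$ fraction of the current weight, and Lemma 3 with parameter $4t$ guards $X$.

Suppose that some $t$ vertices guard $X$. Each step doubles at least one of them. After $i$ full rounds, one of them has weight at least $4^i$, while the total weight is at most $2^in$. Hence $i\le\log_2n$, and we do not fail.

There are $O(\log n)$ scans and $O(t\log n)$ doubling steps. Each step takes $\tilde O(n/t)$ time. This gives the following.

**Lemma 6.** *Given $t$ and a set $X$ of generic boundary points, in $\tilde O(n+|X|)$ time we either find $O(t\alpha(t))$ vertices that guard $X$, or correctly report that $t$ vertices do not suffice.*

### 4.2 Algorithm for Finding Exposed Points

Let $G$ be a set of $k$ vertex guards. Call a generic boundary point *exposed* if it sees no guard, and at most one of its blocks has active guards of both types $L$ and $R$.

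Every point that is blind for $G$ is exposed. Indeed, the sets $A$ of its blocks lie on disjoint arcs that avoid the point, and a word $R^*L^*$ changes letters at most once. Also, adding guards never creates an exposed point.

Given a set $F$ of edges, we want to list their exposed points as open intervals, ignoring nongeneric points.

**Isolating one block.** Build the range trees of Section 4.1.1 for the guards alone. Consider a piece $\sigma$ on an edge of $F$. If a corner of the edge's triangle is a guard, we skip $\sigma$.

For each block with active guards, let $U\subseteq\sigma$ be the set where the first active guard is not of type $L$ and the last is not of type $R$. By Lemma 5, $U$ is an interval, and we can compute it in $\tilde O(1)$ time. Outside $U$, the active guards are all of type $L$ or all of type $R$. Inside $U$, either one of them is visible or both types occur.

Cut $\sigma$ at the ends of these intervals. A part that lies in no interval $U$ is entirely exposed. A part that lies in two or more has no exposed point. There remain $\tilde O(n)$ parts $\sigma'$ in total that lie in exactly one $U$. On each of these, we need the points that see no guard of that one block.

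**Reducing to halfspace queries.** At such a point, some two consecutive active guards $g,g'$ have types $R,L$. Each pair has these types on an interval of $\sigma'$, and different pairs give disjoint intervals. At most two of the intervals reach an end of $\sigma'$. We find them by binary search.

For every other interval, $g$ becomes $R$ inside $\sigma'$ and $g'$ ceases to be $L$ inside $\sigma'$. By Lemma 5, the pairs with these two properties form a range in the list of active guards. We find this range by binary searches at the two ends of $\sigma'$. A pair in the range gives a nonempty interval exactly when the change of $g$ precedes that of $g'$.

Parametrize the line of $\sigma'$ as $x_0+\lambda u$. By Lemma 5(ii), the condition is
$$\frac{\det(a-x_0,\;g-a)}{\det(u,\;g-a)}<\frac{\det(b-x_0,\;g'-b)}{\det(u,\;g'-b)},$$
and both denominators are positive. After clearing them, both sides are affine in $g=(g_1,g_2)$ and affine in $g'=(g'_1,g'_2)$. The condition thus says that the point
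$$(g_1,\;g_2,\;g'_1,\;g'_2,\;g_1g'_1,\;g_1g'_2,\;g_2g'_1,\;g_2g'_2)\in\mathbb R^8$$
lies in a halfspace determined by $\sigma'$.

Only a few pairs are ever consecutive. Sweep a point along the near boundary, maintaining in rank order the guards whose arcs $J(g)$ contain it. Each insertion or deletion creates at most two consecutive pairs. We obtain $O(|G\cap A|)$ *records*, each consisting of a pair and an arc on which that pair is consecutive.

A query asks for the records whose arc contains $\sigma'$, whose first guard has rank in a given interval, and whose point lies in a given halfspace. We handle the first two conditions by a segment tree with secondary range trees. Each record then belongs to $\tilde O(1)$ canonical subsets, and each query becomes $\tilde O(1)$ halfspace queries on such subsets.

**Analysis.** Agarwal and Matoušek [3] proved the following for $K$ points in $\mathbb R^8$ and any $K\le\mu\le K^4$. After $O(\mu^{1+\delta})$ preprocessing time, a halfspace reporting query takes $O((K/\mu^{1/4})\log K)$ time plus the output size.

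All our queries are known in advance. For a subset with $K$ points and $Q$ queries, choose the admissible $\mu$ closest to $(QK)^{4/5}$. Apart from the output, the cost is
$$\tilde O\big((QK)^{4/5+\delta}+K^{1+\delta}+Q\big).\tag{2}$$

We may assume $\delta\le1/5$. For $\gamma\ge1/2$, the Cauchy–Schwarz inequality gives
$$\sum_i(Q_iK_i)^\gamma\le\Big(\sum_iQ_i\Big)^\gamma\Big(\sum_iK_i\Big)^\gamma.$$
Hence (2) also bounds the cost of a whole block with $K$ records and $Q$ queries.

Let block $i$ have $Q_i$ queries and $k_i$ guards that are not at an end of its run. It has $O(k_i+2)$ records. By Section 4.1.1, $\sum_ik_i=\tilde O(k)$. Both $\sum_iQ_i$ and the number of blocks are $\tilde O(n)$. Applying the inequality again, and using $k^{1+\delta}\le(nk)^{4/5}$, we get a total of $\tilde O(n+(nk)^{4/5+\delta})$.

If we only want to know which edges have exposed points, we stop a halfspace query once it exceeds the time bound for an empty answer. The output term then disappears.

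**Lemma 7.** *Given $k$ guards and a set $F$ of edges, we can determine which edges of $F$ have exposed points in $\tilde O(n+(nk)^{4/5+\delta})$ time. With $\tilde O(1)$ more time per interval, we can list these points as disjoint open intervals, each within a piece. All but $\tilde O(n)$ of the intervals start where a guard ceases to be visible.*

### 4.3 Algorithm for a Set of Edges

Next, given a set $F$ of edges, we find guards that leave no exposed point on $F$. Lemma 7 may produce quadratically many intervals, so we first reduce their number by sampling. We need only a standard union bound.

**Lemma 8.** *Let $Y$ be a finite multiset, and suppose that each nonempty $G\subseteq V$ determines a set of bad elements of $Y$. Draw $\ell$ independent uniform samples from $Y$. W.h.p., every $G$ with no bad element in the sample has $O(|Y||G|\log n/\ell)$ bad elements.*

*Proof.* If $|G|=k$ and the fraction of bad elements exceeds $(c+2)k\ln n/\ell$, then the sample misses them with probability at most $n^{-(c+2)k}$. Sum over the at most $n^k$ sets of each size $k\ge1$. ∎

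**Witnesses.** We assign a *witness* to each pair of an edge $e$ and a vertex $v$. If $v$ sees an interval of $e$ of positive length that ends at a point $z$ in the relative interior of $e$, the witness is $z^+$. Otherwise, it is the point just after the start of $e$. The funnel from $v$ to $e$ gives the witness in $\tilde O(1)$ time. The edges of $F$ carry a multiset of $|F|n$ witnesses, which we never list.

**Guarding a sample.** Draw $\ell=\lceil\sqrt{|F|nt}\,\rceil$ witnesses on $F$, and guard them with a set $G_1$ using Lemma 6. By Lemma 8, w.h.p. only $\tilde O(|F|nt/\ell)=\tilde O(\ell)$ witnesses on $F$ are not seen by $G_1$.

**Guarding what remains.** Use Lemma 7 to list the intervals of $F$ exposed for $G_1$. All but $\tilde O(n)$ of them begin with an unseen witness, so there are $\tilde O(n+\ell)$ intervals.

For each interval $I$, collect the point just after its start. Also collect $z^+$ for each $z\in I$ at which some vertex ceases to be visible. By Lemma 5, these vertices are the active ones that have type $R$ at the end of $I$ but not at its start. In each block they form a rank interval of active vertices, which the range tree reports. Each reported vertex accounts for a different unseen witness. We therefore collect a set $X$ of $\tilde O(n+\ell)$ points in $\tilde O(n+\ell)$ time.

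Guard $X$ with a set $G_2$ using Lemma 6. Let $x\in I$ be generic, and let $z^+$ be the last collected point of $I$ before $x$. No vertex ceases to be visible between them, so $N(z^+)\subseteq N(x)$. Thus $G_2$ sees every point of $F$ that was exposed for $G_1$. The set $G_1\cup G_2$ has the property we wanted.

**Lemma 9.** *Given $t\le 2n$ and a set $F$ of edges, we can either find $O(t\alpha(t))$ guards that leave no exposed point on $F$, or correctly report that $t<\mathrm{OPT}$. W.h.p., the time is*
$$\tilde O\big(n+\sqrt{|F|nt}+(nt)^{4/5+\delta}\big).$$

**Combining the algorithms.** Applying Lemma 9 to all edges already gives the exponent $8/5$. To remove the term $n\sqrt t$, we sample once more.

1. Draw a set $F_1$ of $\lceil\sqrt{nt}\,\rceil$ random edges, with replacement. Apply Lemma 9 to $F_1$ to get guards $H_1$.
2. Use Lemma 7 to find the set $F_2$ of all edges that have a point exposed for $H_1$.
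3. Apply Lemma 9 to $F_2$ to get guards $H_2$.
4. Apply Lemma 4 to $M=H_1\cup H_2$, and return $M^*$.

No point is exposed for $M$, so none is blind, and $M^*$ guards $P$. Its size is $O(t\alpha(t))$. The first successful run has $t<2\,\mathrm{OPT}$, whatever the random choices.

No edge of $F_1$ has a point exposed for $H_1$. By Lemma 8, w.h.p. $|F_2|=\tilde O(nt/\sqrt{nt})=\tilde O(\sqrt{nt})$. In both calls to Lemma 9, the middle term is therefore $\tilde O((nt)^{3/4})$, which is dominated by the last. Summing over the $O(\log n)$ values of $t$ proves our main result.

**Theorem 10.** *Let $P$ be a simple polygon with $n$ vertices, no three collinear, and let $\delta>0$ be a constant. A Las Vegas algorithm finds $O(\mathrm{OPT}\cdot\alpha(\mathrm{OPT}))$ vertices that guard all of $P$ in*
$$\tilde O\big(n+(n\cdot\mathrm{OPT})^{4/5+\delta}\big)$$
*time w.h.p. After rescaling $\delta$, the time is $O(n^{8/5+\delta})$ for every input, and $\tilde O(n)$ when $\mathrm{OPT}\le n^{1/4-\delta}$.*

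## 5 Dominating Sets in Visibility Graphs

Finally, we extend Lemma 6 to boundary points that are not generic, such as the vertices themselves. For every $z\in\partial P$, we have
$$N(z)=N(z^-)\cup N(z^+).$$

The right side is contained in the left because visibility regions are closed. For the converse, let $v$ see $z$. The claim is clear if they lie on a common edge, so suppose that they do not. If $z$ is not a vertex, the segment $vz$ touches at most one other vertex, and we can rotate it slightly about $v$, away from that obstacle. If $z$ is a vertex, the segment touches no other vertex. Then $v$ is strictly on the inner side of at least one edge at $z$, and it sees the points of that edge near $z$.

We modify Section 4.1.2 accordingly. The first net guards every $z\in X$ for which $z^-$ or $z^+$ sees at least $n/t$ vertices. The remaining points have $|N(z)|<2n/t$. During a round, we double the weights in $N(z)$ while both $N(z^-)$ and $N(z^+)$ weigh less than $W_0/(4t)$.

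A step still adds less than $W_0/(2t)$ to the total weight, so the bounds on the rounds and the time are unchanged. When a scan finishes, Lemma 3 with parameter $8t$ guards $z^-$ or $z^+$, and hence $z$. Trying $t=1,2,4,\dots$ gives the following.

**Theorem 11.** *Let $P$ be as in Theorem 10. Let $X$ be a set of $m$ points on $\partial P$, each given with an edge containing it, and let $\mathrm{OPT}_X$ be the least number of vertices that guard $X$. We can find $O(\mathrm{OPT}_X\cdot\alpha(\mathrm{OPT}_X))$ vertices that guard $X$ in deterministic $\tilde O(n+m)$ time. Taking $X=V$ approximates minimum dominating set in the visibility graph of $P$ in $\tilde O(n)$ time.*

## References

[1] L. Addario-Berry, O. Amini, J.-S. Sereni, and S. Thomassé. Guarding art galleries: The extra cost for sculptures is linear. In *Proc. SWAT*, 2008.

[2] P. K. Agarwal, N. Alon, B. Aronov, and S. Suri. Can visibility graphs be represented compactly? *Discrete & Computational Geometry*, 12, 1994.

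[3] P. K. Agarwal and J. Matoušek. Dynamic half-space range reporting and its applications. *Algorithmica*, 13:325–345, 1995.

[4] P. K. Agarwal and J. Pan. Near-linear algorithms for geometric hitting sets and set covers. *Discrete & Computational Geometry*, 63:460–482, 2020.

[5] N. Alon, H. Kaplan, G. Nivasch, M. Sharir, and S. Smorodinsky. Weak ε-nets and interval chains. *Journal of the ACM*, 55, 2008.

[6] N. Alon and B. Schieber. Optimal preprocessing for answering on-line product queries. Technical Report 71/87, Tel Aviv University, 1987. arXiv:2406.06321.

[7] S. Ashur, O. Filtser, and M. J. Katz. A constant-factor approximation algorithm for vertex guarding a WV-polygon. arXiv:1907.01228, 2019.

[8] P. Bhattacharya, S. K. Ghosh, and S. Pal. Constant approximation algorithms for guarding simple polygons using vertex guards. arXiv:1712.05492, 2017.

[9] P. Bose, A. Lubiw, and J. I. Munro. Efficient visibility queries in simple polygons. *Computational Geometry*, 23, 2002.

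[10] H. Brönnimann and M. T. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete & Computational Geometry*, 14:463–479, 1995.

[11] J. Cardinal and Y. Yuditsky. Compact representation of semilinear and terrain-like graphs. arXiv:2507.00252, 2025.

[12] T. M. Chan and Q. He. More dynamic data structures for geometric set cover with sublinear update time. In *Proc. SoCG*, 2021.

[13] B. Chazelle. A theorem on polygon cutting with applications. In *Proc. FOCS*, 1982.

[14] K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *Journal of the ACM*, 42, 1995.

[15] A. Efrat and S. Har-Peled. Guarding galleries and terrains. *Information Processing Letters*, 100, 2006.

[16] S. Eidenbenz, C. Stamm, and P. Widmayer. Inapproximability results for guarding polygons and terrains. *Algorithmica*, 31, 2001.

[17] S. K. Ghosh. Approximation algorithms for art gallery problems in polygons. *Discrete Applied Mathematics*, 158:718–722, 2010. Preliminary version, 1987.

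[18] L. J. Guibas and J. Hershberger. Optimal shortest path queries in a simple polygon. *Journal of Computer and System Sciences*, 39, 1989.

[19] L. J. Guibas, J. Hershberger, D. Leven, M. Sharir, and R. E. Tarjan. Linear-time algorithms for visibility and shortest path problems inside triangulated simple polygons. *Algorithmica*, 2, 1987.

[20] J. Hershberger and S. Suri. A pedestrian approach to ray shooting: Shoot a ray, take a walk. *Journal of Algorithms*, 18, 1995.

[21] D.-S. Jang and S.-I. Kwon. Fast approximation algorithms for art gallery problems in simple polygons. arXiv:1101.1346, 2011.

[22] J. King. Fast vertex guarding for polygons. arXiv:1101.3297, 2011.

[23] J. King and D. Kirkpatrick. Improved approximation for guarding simple galleries from the perimeter. *Discrete & Computational Geometry*, 46, 2011.

[24] D. T. Lee and A. K. Lin. Computational complexity of art gallery problems. *IEEE Transactions on Information Theory*, 32, 1986.
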